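\documentclass[reqno,12pt]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{graphicx}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
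\newcommand{\ur}{\mathrm{ur}}

\begin{document}
\title{On the $\ell$-torsion in class groups:\\ a power saving independent of $\ell$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Outside the scope of genus theory, the known power savings over Landau's bound for the $\ell$-torsion $h_\ell(K)$ of a class group tend to $0$ as $\ell$ grows. We prove unconditionally that for every integer $\ell\geq2$ and every $\eta>0$ there is a number field $F$ over which this loss can be avoided. The fields $K=F(\sqrt d)$ satisfy $h_\ell(K)\ll D_K^{\frac12-\frac1{21}}$ for every square-free integer $d$ whose prime factors lie in a certain set of primes of density at least $1-\eta$. They satisfy $h_\ell(K)\leq D_K^{\frac14+\eta}$ for a proportion at least $1-\eta$ of all square-free $d$.
\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be a number field of degree $n$ and absolute discriminant $D_K$, and put $h_\ell(K)=\#\Cl(K)[\ell]$. Landau's estimate for the class number gives
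\begin{equation}\label{eq:landau}
h_\ell(K)\ll_{n,\varepsilon}D_K^{\frac12+\varepsilon},
\end{equation}
while the expected bound is $h_\ell(K)\ll_{n,\ell,\varepsilon}D_K^{\varepsilon}$. Progress is measured by the saving $\delta$ in
\begin{equation}\label{eq:saving}
h_\ell(K)\ll D_K^{\frac12-\delta+\varepsilon}.
\end{equation}
For $\ell=2$, the saving $\frac1{2n}$ was obtained in \cite{BSTTTZ20} and improved for $n\geq5$ by Bonolis \cite{Bon25}. For general $\ell$ the standard tool is a lemma of Ellenberg and Venkatesh \cite[Lemma 2.3]{EV07}, which turns small split primes into a saving. This saving is at most $\frac1{2\ell}$, even under the Generalized Riemann Hypothesis and even for quadratic extensions of a fixed field.

We obtain savings that do not depend on $\ell$.

\begin{thm}\label{thm:main}
Let $\ell\geq2$ be an integer and let $0<\eta\leq10^{-3}$. There exist a number field $F$ and a set $\cQ$ of primes, of natural density at least $1-\eta$, such that the fields $K_d=F(\sqrt d)$ have the following properties.
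\begin{itemize}
\item[$i)$] For every square-free integer $d$ whose prime factors all lie in $\cQ$,
\[
h_\ell(K_d)\ll_{\ell,F}D_{K_d}^{\frac12-\frac1{21}}.
\]
\item[$ii)$] The inequality
\[
h_\ell(K_d)\leq D_{K_d}^{\frac14+\eta}
\]
holds on a subset of the square-free integers of lower relative density at least $1-\eta$.
\end{itemize}
\end{thm}

Part $(i)$ passes the limit $\frac1{2\ell}$ for every $\ell\geq11$, and part $(ii)$ for every $\ell\geq3$. The theorem falls short of the conjecture, and its scope is limited in two further ways. The field $F$ depends on $\ell$, so nothing follows for quadratic extensions of $\Q$. Also, the $2$-part of $h_\ell(K_d)$ is controlled by genus theory, so the new information concerns odd torsion.

\section{Outline of the proof}
Our starting point is an idea of Shankar and Tsimerman \cite{ShT21}. If the $\ell$-torsion of an elliptic curve is rational over $K$, then its $\ell$-Selmer group contains \emph{two} copies of $\Cl(K)[\ell]$. The Birch and Swinnerton-Dyer formula then converts a subconvexity bound into a saving in \eqref{eq:saving}. For curves with complex multiplication this formula is available in many cases \cite{BF24}, but only when the central $L$-value is non-zero. We therefore construct $F$ so that most factors of the $L$-function can be shown not to vanish, and we treat the remaining factors with \eqref{eq:landau}.

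\subsection{The field $F$}
Let $k=\Q(\sqrt{-7})$ and write $2\cO_k=\fp\overline{\fp}$. The curve
\[
E:\ y^2+xy=x^3-x^2-2x-1
\]
has conductor $49$ and complex multiplication by $\cO_k$. Let $\psi$ be its Hecke character. We build $F$ in three steps.

First, put $M=k(E[56\ell])$. This is an abelian extension of $k$, unramified outside $14\ell$. It contains the $56\ell$-th roots of unity, hence $\sqrt u$ for every square-free $u\mid14\ell$ of either sign. Since $E$ has potentially good reduction and $E[4]\subset E(M)$, it has good reduction everywhere over $M$ (see \cite[\S2]{ST68}).

Second, fix an integer $b$ with $2^b\geq4/\eta$ and a prime
\begin{equation}\label{eq:p}
p\equiv7\pmod 8,\qquad p>\max\bigl\{\ell,\ 2^{b+2}[M:\Q]/\eta\bigr\}.
\end{equation}
Choose a prime $r\equiv1\pmod{7p}$, and write $r\cO_k=\fr\overline{\fr}$. Let $C/k$ be the subextension of degree $p$ of the ray class field modulo $\fr$. It is totally ramified at $\fr$ and unramified elsewhere. Put $N=14\ell r$ and
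\[
\cQ=\{q\nmid N:\ \text{no prime of $k$ above $q$ splits in $C$}\}.
\]
The Galois closure of $C/\Q$ has group $(\Z/p\Z)\wr(\Z/2\Z)$. By Chebotarev's theorem, $\cQ$ has density $\frac12(1-\frac1p)^2+\frac12(1-\frac1p)\geq1-\eta$.

Third, put $F_0=MC$ and $F_\infty=F_0(E[\fp^\infty])$. As $E[4]\subset E(F_0)$, this is a $\Z_2$-extension of $F_0$. It contains the $\Z_2$-extension $k_\infty$ of $k$ unramified outside $\fp$, so $F_\infty=F_0k_\infty$. Let $F_j$ be its layer of degree $2^j$. For an algebraic extension $K'/k$, let $\cX(K')\subset H^1(K',\F_2)$ be the group of characters unramified outside $\fp$. We use the following theorem; see also \cite{OV16}.

\begin{thm}[Cri\c{s}an--M\"uller \cite{CM20}]\label{thm:mu}
Let $K'/k$ be finite and abelian. The Galois group of the maximal abelian pro-$2$ extension of $K'k_\infty$ unramified outside $\fp$ is a finitely generated $\Z_2$-module.
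\end{thm}

Thus $R=\dim_{\F_2}\cX(F_\infty)$ is finite. Fix $a$ with $2^a>2R$ and define
\[
F=F_{a+b},\qquad H=\Gal(F/F_a).
\]
The Sylow $p$-subgroup $\Delta$ of $\Gal(F_\infty/k)$ has order $p$ and is the inertia group at $\fr$. We also write $\Delta$ for its image in $\Gal(F/k)$. From now on, implied constants may depend on $\ell$, $\eta$, $F$ and $\varepsilon$.

\subsection{Three propositions}
Let $\Xi$ be the set of characters of $\Gal(F/k)$ that are non-trivial on $\Delta$ and non-trivial on $H$, and put $m=\#\Xi$. The order of every $\xi\in\Xi$ is divisible by $2^{a+1}p$. Let $f_\xi$ be the newform of weight $2$ attached to $\psi\xi$. Its level divides a power of $N$.

Let $\cD$ be the set of square-free $d\neq1$ with $d\equiv1\pmod4$ and $(d,N)=1$, and let $\chi_d$ be the character of $\Q(\sqrt d)$. For $d\in\cD$ we have $D_{K_d}=D_F^2|d|^{[F:\Q]}$. Since $2m\leq[F:\Q]$, it follows that
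\begin{equation}\label{eq:disc}
|d|^m\leq D_{K_d}^{1/2}.
\end{equation}
We write $L_\xi(d)=L(f_\xi\otimes\chi_d,1)$ for the central value.

\begin{prop}\label{prop:bsd}
Let $d\in\cD$, and assume that $L_\xi(d)\neq0$ for all $\xi\in\Xi$. Then
\[
h_\ell(K_d)\ll D_{K_d}^{\frac14+\frac\eta3}\prod_{\xi\in\Xi}|L_\xi(d)|.
\]
\end{prop}

\begin{prop}\label{prop:every}
If all prime factors of $d\in\cD$ lie in $\cQ$, then $L_\xi(d)\neq0$ for all $\xi\in\Xi$.
\end{prop}

\begin{prop}\label{prop:most}
For each $\xi\in\Xi$, the set of $d\in\cD$ with $L_\xi(d)=0$ has upper relative density at most $1/p$ in $\cD$.
\end{prop}

\subsection{Deduction of Theorem \ref{thm:main}}
Blomer, Harcos and Michel \cite{BHM07} proved that the central value of a fixed newform of any level and nebentypus, twisted by a primitive character of conductor $c$, is $O(c^{\frac12-\frac18(1-2\theta)+\varepsilon})$ with $\theta=\frac7{64}$. Hence
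\begin{equation}\label{eq:sub}
L_\xi(d)\ll|d|^{\frac{103}{256}+\varepsilon}.
\end{equation}
For $|d|\asymp X$, the approximate functional equation expresses $L_\xi(d)$ through Dirichlet polynomials of length $X^{1+\varepsilon}$. Heath-Brown's quadratic large sieve \cite{HB95} therefore gives the standard estimate $\sum_{d\in\cD,\,|d|\leq X}|L_\xi(d)|^2\ll X^{1+\varepsilon}$. In particular,
\begin{equation}\label{eq:large}
\#\bigl\{d\in\cD:\ |d|\leq X,\ |L_\xi(d)|>|d|^\eta\text{ for some }\xi\in\Xi\bigr\}\ll X^{1-\eta}.
\end{equation}

In part $(i)$ we may assume $d\in\cD$, because $\sqrt{-1}\in F$. Propositions \ref{prop:bsd} and \ref{prop:every}, together with \eqref{eq:disc} and \eqref{eq:sub}, give
\[
h_\ell(K_d)\ll D_{K_d}^{\frac14+\frac{103}{512}+\frac\eta3+\varepsilon}.
\]
This is enough, since $\frac14+\frac{103}{512}+10^{-3}<\frac12-\frac1{21}$.

For part $(ii)$, recall that the vanishing of the central value of a newform of weight $2$ is invariant under Galois conjugation \cite{Shi77}. So the vanishing of $L_\xi(d)$ depends only on the $\Gal(\overline{\Q}/k)$-orbit of $\xi$. Every orbit has at least $2^{a-1}(p-1)$ elements, while $m\leq2^{a+b}(p-1)[M:k]$. Thus there are at most $2^b[M:\Q]$ orbits, a bound independent of $p$. By Proposition \ref{prop:most} and \eqref{eq:p}, all the $L_\xi(d)$ are non-zero outside a subset of $\cD$ of upper relative density at most $\eta/4$. After also removing the set in \eqref{eq:large}, Proposition \ref{prop:bsd} and \eqref{eq:disc} give
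\[
h_\ell(K_d)\ll D_{K_d}^{\frac14+\frac\eta3+\frac\eta2}.
\]
This implies the required inequality when $|d|$ is large.

Finally, the multiples of $r$ form a proportion less than $\eta/4$ of the square-free integers. With finitely many exceptions, any other square-free integer is uniquely of the form $ud$, where $u\mid14\ell$ is square-free and $d\in\cD$. Since $K_{ud}=K_d$, the theorem follows. \qed

\section{Previous results}
The table lists some known values of $\delta$ in \eqref{eq:saving}. A longer list is given in \cite{Bon25}.

\begin{center}
\resizebox{\textwidth}{!}{%
\begin{tabular}{|l|c|c|c|l|}
\hline
\textbf{Source} & $\boldsymbol{\delta}$ & $\boldsymbol{n}$ & $\boldsymbol{\ell}$ & \textbf{Restrictions or hypotheses}\\
\hline
Gauss & $1/2$ & $2$ & $2$ & \\ \hline
\cite{KW22} & $1/2$ & & prime & $\ell$-extensions of a fixed field\\ \hline
\cite{CK25} & $0.1806$ & $2$ & $3$ & \\ \hline
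\cite{BSTTTZ20} & $0.2215\ldots$ & $3,4$ & $2$ & \\ \hline
\cite{Bon25} & $\frac{15}{28n}-\frac{3}{28n(n-1)}$ & $\geq5$ & $2$ & \\ \hline
\cite{EV07} & $\frac1{2\ell(n-1)}$ & any & any & GRH\\ \hline
\cite{ShT21} & $1/4$ & any & $\leq5$ & Hasse--Weil, refined BSD and GRH\\ \hline
Theorem \ref{thm:main} & $1/21$ & $2[F:\Q]$ & any & $K=F(\sqrt d)$, prime factors of $d$ in $\cQ$\\ \hline
\end{tabular}}
\end{center}

\medskip
Wang \cite{Wan21} obtained unconditional savings, depending on $\ell$, for non-cyclic elementary abelian extensions. Recently, Frei, Sofos and Widmer \cite{FSW26} deduced pointwise savings for general $\ell$ from the quasi-Riemann hypothesis (see \cite{OAI26} and \cite{Liu26}). We do not use these zero-free regions. The savings proved on average over families, for instance in \cite{EPW17}, \cite{HP17} and \cite{KT24}, also tend to $0$ as $\ell$ grows.

The closest earlier work is \cite{ShT21}, and Proposition \ref{prop:bsd} is an unconditional form of its argument for one part of the class group. The proof of Proposition \ref{prop:every} uses the genus theory behind Kida's formula \cite{Kid80}. Proposition \ref{prop:most} is proved by a moment calculation of the kind introduced by Heath-Brown \cite{HB93} and developed for general Galois modules by Smith \cite{Smi22}. We give a direct proof of the case that we need.

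\subsection{An application}
\begin{cor}
With $F$ and $\cQ$ as in Theorem \ref{thm:main}, all but $O(X^{1-\eta})$ primes $q\in\cQ$ with $q\leq X$ satisfy
\[
h_\ell(F(\sqrt q))\leq D_{F(\sqrt q)}^{\frac14+\eta}.
\]
Under the Lindel\"of hypothesis for the quadratic twists of the forms $f_\xi$, there are only finitely many exceptions in $\cQ$.
\end{cor}
\begin{proof}
Apply Propositions \ref{prop:bsd} and \ref{prop:every} to $d=\pm q$. By \eqref{eq:disc}, the inequality holds for all large $q$ outside the set in \eqref{eq:large}. The Lindel\"of hypothesis makes this set finite.
\end{proof}

\section{Proof of Proposition \ref{prop:bsd}}
Fix $d\in\cD$ and write $K=K_d$ and $K_\infty=F_\infty(\sqrt d)$. The primes dividing $d$ are unramified in $F_\infty$. Hence $\Gal(K/k)=\Gal(F/k)\times\langle\sigma\rangle$, where $\sigma$ generates $\Gal(K/F)$, and similarly for $K_\infty$. For a finite group $J$, put $e_J=(\#J)^{-1}\sum_{g\in J}g$.

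\subsection{Some lemmas}
Part $(ii)$ of the first lemma will be used in Section \ref{sec:L}.

\begin{lem}\label{lem:genus}
\begin{itemize}
\item[$i)$] We have $h_2(K)\ll|d|^\varepsilon$.
\item[$ii)$] If all prime factors of $d$ lie in $\cQ$, then $\dim_{\F_2}(1-e_\Delta)\cX(K_\infty)\leq2R$.
\end{itemize}
\end{lem}
\begin{proof}
Let $F'$ be $F$ or $F_\infty$, and let $K'=F'(\sqrt d)$. Write $\cX_d$ for the group of characters of order at most $2$ that are unramified outside $\fp d$. The extension $K'/F'$ is unramified outside $d$. The sequence $0\to\F_2\to\F_2[\Gal(K'/F')]\to\F_2\to0$ and Shapiro's lemma therefore give a $\Delta$-equivariant exact sequence
\begin{equation}\label{eq:rescor}
\cX_d(F')\xrightarrow{\ \mathrm{res}\ }\cX_d(K')\xrightarrow{\ \mathrm{cor}\ }\cX_d(F').
\end{equation}
The inertia group at a prime $w\mid d$ has exactly one character of order $2$. Thus $\#\cX_d(F)\ll2^{[F:\Q]\omega(d)}$, and $h_2(K)\leq\#\cX_d(K)\leq(\#\cX_d(F))^2$. This proves $(i)$.

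In the situation of $(ii)$, the decomposition group in $\Gal(F_\infty/k)$ of a prime $w\mid d$ surjects onto $\Gal(C/k)$, so it contains $\Delta$. Hence, for $\chi\in\cX_d(F_\infty)$ and $g\in\Delta$, the character $g\chi$ is ramified at $w$ if and only if $\chi$ is. It follows that $\chi-g\chi\in\cX(F_\infty)$. So $(1-e_\Delta)\cX_d(F_\infty)$ has dimension at most $R$, and \eqref{eq:rescor} gives the claim.
\end{proof}

Put $e_0=(1-e_\Delta)(1-e_H)$, and let $A$ be the image of the endomorphism $2^bpe_0$ of $\Res_{F/k}E$. This is an abelian variety over $k$ of dimension $m$, independent of $d$, with good reduction outside $N$. Let $A_d$ be its quadratic twist by $d$. As $\Xi$ is closed under inversion,
\begin{equation}\label{eq:LA}
L(A_d/k,1)=\prod_{\xi\in\Xi}|L_\xi(d)|^2.
\end{equation}

For an abelian variety $B/k$ with N\'eron model $\mathcal B$, give $\Lie(B)\otimes_\Q\mathbb R$ the Haar measure for which $\Lie(\mathcal B)$ has covolume $1$. Let $\Omega(B)$ be the covolume of $H_1(B(\mathbb C),\Z)$, and let $c_v(B)$ be the Tamagawa numbers.

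\begin{thm}[{Burungale--Flach \cite[Theorem 1.2 and its first corollary]{BF24}}]\label{thm:BF}
Let $B/k$ be an abelian variety such that $\mathrm{End}_k(B)$ is the ring of integers of a CM field of degree $2\dim B$. If $L(B/k,1)\neq0$, then $B(k)$ and the Tate--Shafarevich group $\Sha(B/k)$ are finite, and
\[
\frac{L(B/k,1)}{\Omega(B)}=\frac{\#\Sha(B/k)\prod_vc_v(B)}{\#B(k)\,\#B^\vee(k)}.
\]
\end{thm}

\begin{lem}\label{lem:sel}
If $L_\xi(d)\neq0$ for all $\xi\in\Xi$, then for every integer $t\geq1$,
\[
\#\Sel_t(A_d/k)\ll|d|^m\prod_{\xi\in\Xi}|L_\xi(d)|^2.
\]
\end{lem}
\begin{proof}
The commutative semisimple algebra $k\otimes e_0\Q[\Gal(F/k)]$ has dimension $2m$ and embeds in $\mathrm{End}_k(A_d)\otimes\Q$. Hence $A_d$ is $k$-isogenous to a product of varieties as in Theorem \ref{thm:BF}. By \eqref{eq:LA} and isogeny invariance \cite[Theorem I.7.3]{Mil06}, the conclusions of that theorem hold for $A_d$.

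The finite groups $A_d(k)$ and $A_d^\vee(k)$ embed in the torsion of $A$ and $A^\vee$ over $k(\sqrt d)$. Reducing at two fixed good primes of different residue characteristics shows that their orders are $O(1)$. Therefore
\[
\#\Sel_t(A_d/k)\leq\#A_d(k)\,\#\Sha(A_d/k)\ll\frac{L(A_d/k,1)}{\Omega(A_d)}.
\]

It remains to find the period. Let $k'=k(\sqrt d)$, and let $\mathcal A$ and $\mathcal A_d$ be the N\'eron models of $A$ and $A_d$. At each prime, either $k'/k$ is unramified, or it is tamely ramified and $A$ has good reduction. So the N\'eron model of $A$ over $k'$ is $\mathcal A\otimes\cO_{k'}$. By \'etale descent in the first case and \cite[Theorem 4.2]{Edi92} in the second, $\Lie(\mathcal A_d)$ is the part of $\Lie(\mathcal A)\otimes\cO_{k'}$ on which $\Gal(k'/k)$ acts by $-1$. That is, $\Lie(\mathcal A_d)=\sqrt d\,\Lie(\mathcal A)$. The two period lattices coincide, so $\Omega(A_d)=|d|^{-m}\Omega(A)$.
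\end{proof}

\subsection{From Selmer groups to class groups}
Write $\ell=2^ct$ with $t$ odd. By Lemma \ref{lem:genus},
\begin{equation}\label{eq:odd}
h_\ell(K)\leq h_2(K)^ch_t(K)\ll D_K^\varepsilon\,\#\mathcal C,\qquad\text{where }\mathcal C=\Cl(K)/t\Cl(K).
\end{equation}
The idempotent $e=e_0(1-e_{\langle\sigma\rangle})$ has denominator prime to $t$, so $\mathcal C=e\mathcal C\oplus(1-e)\mathcal C$.

The second summand is the sum of the groups $e_J\mathcal C$ for $J=\Delta,H,\langle\sigma\rangle$. Since $\#J$ is prime to $t$, we have $\#e_J\mathcal C=h_t(K^J)$. Moreover, $K^{\langle\sigma\rangle}=F$ and $D_{K^J}\leq D_K^{1/\#J}$. Thus \eqref{eq:landau} gives
\begin{equation}\label{eq:old}
\#(1-e)\mathcal C\ll D_K^{\frac1{2p}+\frac1{2^{b+1}}+\varepsilon}\leq D_K^{\frac\eta4+\varepsilon}.
\end{equation}

We turn to $e\mathcal C$. As $E[t]\subset E(K)$, class field theory identifies $\Hom(\mathcal C,E[t])$ with the everywhere unramified classes in $H^1(K,E[t])$. The curve $E/K$ has good reduction at every finite place $v$, so $H^1(K_v^{\ur}/K_v,E)=0$ by \cite[Proposition I.3.8]{Mil06}. There are no real places. We obtain a Galois-equivariant inclusion
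\[
\Hom(\mathcal C,E[t])\subset\Sel_t(E/K).
\]
The element $e$ is invariant under $g\mapsto g^{-1}$, and it is supported on $\Gal(K/M)$, which acts trivially on $E[t]\cong(\Z/t\Z)^2$. Hence $e\Hom(\mathcal C,E[t])=\Hom(e\mathcal C,E[t])$, a group of order $(\#e\mathcal C)^2$.

The image of $2^{b+1}pe$ on $\Res_{K/k}E$ is $A_d$. It is a direct factor up to an isogeny of degree prime to $t$, so $e\Sel_t(E/K)\cong\Sel_t(A_d/k)$. Lemma \ref{lem:sel} and \eqref{eq:disc} now yield
\[
\#e\mathcal C\ll|d|^{m/2}\prod_{\xi\in\Xi}|L_\xi(d)|\leq D_K^{1/4}\prod_{\xi\in\Xi}|L_\xi(d)|.
\]
Combined with \eqref{eq:odd} and \eqref{eq:old}, this proves Proposition \ref{prop:bsd}. \qed

\section{The relevant $L$-values}\label{sec:L}
Fix $\xi\in\Xi$ and an embedding $\overline\Q\subset\overline\Q_2$ inducing $\fp$. Let $\psi_\fp:G_k\to\Z_2^\times$ describe the action on $E[\fp^\infty]$. It has infinite image on the decomposition group of every finite place. Put $\cO=\Z_2[\xi]$ and
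\[
T_d=\Ind_k^{\Q}\cO(\psi_\fp\xi\chi_d),\qquad V_d=T_d\otimes\Q.
\]

\begin{thm}[{Burungale--Tian \cite[Theorem 3.1]{BT25}}]
Let $g$ be a CM newform of weight $2$ and any nebentypus, and let $\lambda$ be any prime of its Hecke field. If the Bloch--Kato Selmer group $H^1_f(\Q,V_\lambda(g)(1))$ vanishes, then $L(g,1)\neq0$.
\end{thm}

Up to extension of scalars, $V_d$ is $V_\lambda(g)(1)$ for some $\lambda\mid2$, where $g$ is $f_\xi\otimes\chi_d$ or its complex conjugate, according to the normalization. In either case,
\begin{equation}\label{eq:converse}
H^1_f(\Q,V_d)=0\quad\Longrightarrow\quad L_\xi(d)\neq0.
\end{equation}

\subsection{Proof of Proposition \ref{prop:every}}
Let $W=\Q_2(\xi)(\psi_\fp\xi\chi_d)$, so that $H^1_f(\Q,V_d)=H^1_f(k,W)$. Suppose that this group contains a class $z\neq0$. By definition, $z$ is unramified at the primes not above $2$. At $\overline\fp$ the representation $W$ is potentially unramified and has no invariants, so $H^1_f(k_{\overline\fp},W)=0$. Thus $z$ is unramified outside $\fp$.

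The abelian group $\Gal(K_\infty/k)$ acts on $W$ through a non-trivial character, so its first cohomology group vanishes. Hence $z$ restricts to a non-zero equivariant homomorphism $Y\to W$, where $Y$ is the Galois group of the maximal abelian pro-$2$ extension of $K_\infty$ unramified outside $\fp$. As $\Delta$ acts on $W$ through $\xi|_\Delta\neq1$, this homomorphism factors through $Y'=(1-e_\Delta)Y$.

The character $\psi_\fp\xi\chi_d$ therefore occurs in $Y'\otimes\overline\Q_2$, and so do all its conjugates over $\Q_2$. There are at least $2^a$ of them, because $\psi_\fp\chi_d$ takes values in $\Z_2^\times$ and $2^{a+1}$ divides the order of $\xi$. On the other hand, Lemma \ref{lem:genus}$(ii)$ and Nakayama's lemma show that $Y'$ is generated over $\Z_2$ by at most $2R<2^a$ elements. This is a contradiction, and \eqref{eq:converse} completes the proof. \qed

\subsection{The residual Selmer group}
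We now prepare the proof of Proposition \ref{prop:most}. Let $\F$ be the residue field of $\cO$. It contains the $p$-th roots of unity, so $\#\F>p$. The module
\[
U=T_d\otimes_\cO\F=\Ind_k^\Q\F(\xi)
\]
does not depend on $d$. Put $U^*=\Hom(U,\F_2)$.

The modules $\F(\xi)$ and $\F(\xi^{-1})$ are simple over $\F_2[G_k]$. They are not isomorphic, since $-1$ is not a power of $2$ modulo $p$ by \eqref{eq:p}. They are ramified at $\fr$, whereas their conjugates under $\Gal(k/\Q)$ are not. It follows that
\begin{equation}\label{eq:simple}
U,\ U^*,\ \F_2\ \text{ are pairwise non-isomorphic simple $\F_2[G_\Q]$-modules.}
\end{equation}

Let $L$ be the Galois closure of $F/\Q$, which is abelian over $k$, and let $\Gamma=\Gal(L/\Q)$. The Sylow $p$-subgroup of $\Gamma$ is normal and has no non-zero fixed vector in $U$ or $U^*$. Hence $H^1(\Gamma,U)=H^1(\Gamma,U^*)=0$. So a non-zero global class with values in $U$ or $U^*$ restricts to a non-zero homomorphism on $G_L$.

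For a prime $q$, let $H^1_f(\Q_q,T_d)$ be the preimage of $H^1_f(\Q_q,V_d)$, and let $\cL_q$ be its image in $H^1(\Q_q,U)$. This subspace depends only on the class of $d$ in $\Q_q^\times/\Q_q^{\times2}$. It is the unramified subgroup $H^1_{\ur}$ if $q\nmid Nd$. At the real place, $H^1(\mathbb R,U)=0$ and we put $\cL_\infty=0$. Let $\mathcal S_d\subset H^1(\Q,U)$ be the Selmer group defined by these conditions.

The lattice $H^1_f(\Q,T_d)$ is saturated in $H^1(\Q,T_d)$, so its reduction embeds in $\mathcal S_d$. By \eqref{eq:converse},
\begin{equation}\label{eq:vanish}
L_\xi(d)=0\quad\Longrightarrow\quad\#\mathcal S_d\geq\#\F\geq p+1.
\end{equation}

\begin{lem}\label{lem:local}
\begin{itemize}
\item[$i)$] We have $\prod_v\#\cL_v/\#H^0(\Q_v,U)=1$.
\item[$ii)$] If $q\mid d$ splits completely in $L$, then $H^1(\Q_q,U)=\cL_q\oplus H^1_{\ur}$. Consequently the annihilator $\cL_q^\perp\subset H^1(\Q_q,U^*)$ is also a complement to the unramified subgroup.
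\end{itemize}
\end{lem}
\begin{proof}
The module $H^1_f(\Q_q,T_d)$ is saturated, and $H^0(\Q_q,T_d)=0$. Therefore
\[
\dim_\F\cL_q=\dim H^1_f(\Q_q,V_d)+\dim_\F H^0(\Q_q,U).
\]
The first term on the right is $1$ for $q=2$ and $0$ otherwise. Since $\dim_\F H^0(\mathbb R,U)=1$, this gives $(i)$.

In $(ii)$, inertia $I_q$ acts on $T_d$ through $\pm1$, and $G_{\Q_q}$ acts trivially on $T_d/2T_d$. Thus $H^1(\Q_q,T_d)=H^1(I_q,T_d)=T_d/2T_d$. This group is torsion and surjects onto $H^1(I_q,U)=U$. So $\cL_q$ surjects onto $H^1(I_q,U)$, and both have dimension $2$ over $\F$.
\end{proof}

We shall use the Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW08}. In our situation it says that, for any local conditions $(\cL_v')$, the order of the Selmer group divided by the order of the dual Selmer group is $\prod_v\#\cL'_v/\#H^0(\Q_v,U)$.

Write $H^1_\Sigma(U)$ for the global classes unramified outside $\Sigma$. By Chebotarev's theorem we can fix a finite set $S$, containing $\infty$ and the primes dividing $N$, such that no non-zero class in $H^1_S(U)$ or $H^1_S(U^*)$ is locally trivial at all places of $S$. The Greenberg--Wiles formula then provides, for each $q\notin S$, a subspace $Z_q\subset H^1_{S\cup\{q\}}(U)$ mapping isomorphically onto $H^1(\Q_q,U)/H^1_{\ur}$. We choose $Z_q^*$ for $U^*$ in the same way.

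\subsection{A bilinear estimate}
The next lemma is standard, and we include the short proof.

\begin{lem}\label{lem:bilinear}
Let $L'$ be a subfield of $L$ and let $2\leq Y\leq Z$. Let $q$ range over a set of primes up to $2Y$, and let the $\phi_q$ be pairwise distinct quadratic Hecke characters of $L'$, with $\phi_q$ unramified outside $S\cup\{q\}$. There is $\kappa>0$, depending only on $L$, such that
\[
\sum_q\sum_{\mathrm N\mathfrak Q\leq2Z}\alpha_q\beta_{\mathfrak Q}\phi_q(\mathfrak Q)\ll Y^{1-\kappa}Z
\]
for all coefficients bounded by $1$, where $\mathfrak Q$ runs over prime ideals of $L'$.
\end{lem}
\begin{proof}
Call the sum $\Theta$. By H\"older's inequality, for any integer $j\geq1$ there are numbers $\alpha'_q$ of modulus $1$ such that
\[
|\Theta|^j\ll_jY^{j-1}\sum_{\mathrm N\mathfrak b\leq(2Z)^j}\Bigl|\sum_q\alpha'_q\phi_q(\mathfrak b)\Bigr|.
\]
For $q\neq\tilde q$, the character $\phi_q\phi_{\tilde q}$ is non-principal, with modulus of norm $Y^{O(1)}$. By Landau's bound for character sums, its sum over the ideals of norm at most $x$ is $O(Y^{c_1}x^{1-c_2})$, for constants $c_1,c_2>0$. The Cauchy--Schwarz inequality shows that the square of the sum over $\mathfrak b$ is
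\[
\ll Z^j\bigl(YZ^j+Y^{2+c_1}Z^{j(1-c_2)}\bigr).
\]
This is $O(YZ^{2j})$ once $jc_2\geq1+c_1$. We may then take $\kappa=1/(2j)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:most}}
An element $d\in\cD$ is determined by $|d|$. Let $X$ be large, and let $B_1,B_2$ be large constants. Put
\[
y=(\log X)^{B_1},\qquad\rho=1+(\log\log X)^{-2},
\]
and divide $(y,\infty)$ into the intervals $(y\rho^j,y\rho^{j+1}]$. A \emph{box} is a set of $d\in\cD$ of the form
\[
|d|=d_0q_1\cdots q_s,\qquad q_i\in I_i\text{ prime},
\]
where $d_0$ is fixed and has no prime factor above $y$, and $I_1,\dots,I_s$ are distinct intervals of the partition. We require that the box lies in $[-X,X]$, that $d_0\leq(\log X)^{B_2}$, that $s\leq2\log\log X$, and that at least $\frac14\log\log X$ of the $I_i$ lie above $\exp(\sqrt{\log X})$.

The boxes are disjoint, and they cover all but $O(XB_1/B_2)+o(X)$ of the $d\in\cD$ with $|d|\leq X$. Indeed, the mean of $\log d_0$ is $O(\log y)$, and the conditions on the number of prime factors follow from the Tur\'an--Kubilius inequality. The integers with two prime factors in one interval, and those larger than $X\rho^{-2\log\log X}$, number $o(X)$.

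\begin{lem}\label{lem:moment}
If $B_1$ is large enough in terms of $F$, then for any fixed $B_2$ the mean of $\#\mathcal S_d$ over a box is at most $2+o(1)$ as $X\to\infty$, uniformly in the box.
\end{lem}

By \eqref{eq:vanish}, the lemma shows that $L_\xi(d)$ vanishes for a proportion at most $1/p+o(1)$ of each box. Letting $X\to\infty$ and then $B_2\to\infty$ proves Proposition \ref{prop:most}.

\begin{proof}[Proof of Lemma \ref{lem:moment}]
Put $\Sigma_0=S\cup\{q:q\mid d_0\}$, $\cP=\{q_1,\dots,q_s\}$ and $\Sigma=\Sigma_0\cup\cP$. For large $X$ we have $\#\Sigma\leq3\log\log X$, and the divisor bound gives
\begin{equation}\label{eq:small}
\#H^1_{\Sigma_0}(U)+\#H^1_{\Sigma_0}(U^*)\ll(\#U)^{\omega(d_0)}=(\log X)^{o(1)}.
\end{equation}
With $\mathcal Y=\prod_{v\in\Sigma}\cL_v^\perp$, local duality gives
\begin{equation}\label{eq:expand}
\#\mathcal S_d=\frac1{\#\mathcal Y}\sum_{x\in H^1_\Sigma(U)}\ \sum_{(y_v)\in\mathcal Y}(-1)^{\sum_v\langle x,y_v\rangle_v}.
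\end{equation}
Let $J_x$ be the set of $i$ such that $x$ is ramified at $q_i$, and let $J_y$ be the set of $i$ such that $y_{q_i}$ is ramified. Define $\Theta_1,\dots,\Theta_4$ as the contributions to \eqref{eq:expand} of the terms for which, respectively,
\begin{enumerate}
\item $J_x=\varnothing$;
\item $J_y=\varnothing$;
\item $J_x=J_y$ has exactly one element;
\item there are $i\in J_x$ and $j\in J_y$ with $i\neq j$.
\end{enumerate}
These cases cover all terms, and only the first two overlap. The overlap is a sum of characters over a subgroup of $\mathcal Y$, so it is non-negative. Hence $\#\mathcal S_d\leq\Theta_1+\Theta_2+\Theta_3+\Theta_4$.

\subsubsection*{The terms $\Theta_1$, $\Theta_2$ and $\Theta_3$}
Let $\cP'$ be the set of primes in $\cP$ that split completely in $L$. The term $\Theta_1$ counts the classes of $\mathcal S_d$ that are unramified on $\cP$. By Lemma \ref{lem:local}$(ii)$, these belong to $H^1_{\Sigma_0}(U)$ and are locally trivial on $\cP'$.

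To evaluate $\Theta_2$, replace $\cL_q$ by $\cL'_q=\cL_q+H^1_{\ur}$ for $q\in\cP$. Then $\Theta_2$ is the order of the resulting Selmer group divided by $\prod_{q\in\cP}[\cL_q':\cL_q]$. By the Greenberg--Wiles formula and Lemma \ref{lem:local}$(i)$, this quotient is the order of the dual Selmer group. The classes in that group belong to $H^1_{\Sigma_0}(U^*)$ and are locally trivial on $\cP'$.

Let $z$ be a non-zero class in $H^1_{\Sigma_0}(U)$ or $H^1_{\Sigma_0}(U^*)$. Composing $z|_{G_L}$ with a suitable linear form gives a non-trivial quadratic character of $L$ whose conductor has norm $O(d_0^{[L:\Q]})$. We apply the Siegel--Walfisz theorem over $L$ (see \cite{Gol70}) to an interval $I_i$ above $\exp(\sqrt{\log X})$. It shows that a proportion at least $c_0=1/(3[L:\Q])$ of the primes $q\in I_i$ split completely in $L$ and satisfy $z|_{\Q_q}\neq0$.

The $q_i$ vary independently. So $z$ is locally trivial on $\cP'$ for a proportion at most $(1-c_0)^{\frac14\log\log X}$ of the box. By \eqref{eq:small}, the means of $\Theta_1$ and $\Theta_2$ are each at most $1+o(1)$. Lemma \ref{lem:local}$(ii)$ also gives
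\[
|\Theta_3|\leq s\cdot\#U\cdot\#H^1_{\Sigma_0}(U)\cdot2^{1-\#\cP'},
\]
and the mean of $2^{-\#\cP'}$ is at most $(1-c_0/2)^{\frac14\log\log X}$. Thus $\Theta_3$ has mean $o(1)$.

\subsubsection*{The term $\Theta_4$}
We split the sum of $\Theta_4$ over the box into bilinear sums. Fix $J_x$ and $J_y$, and choose $i\neq j$ as in case (4). Fix all the primes of $\cP$ except $q_i$ and $q_j$. Call these two primes $q$ and $q'$, in such a way that $q'$ lies in the higher interval, and put $\Sigma'=\Sigma\setminus\{q,q'\}$.

Restrict $q$ and $q'$ to fixed square classes at every place of $\Sigma'$. Fix also the value of $\bigl(\frac{q'}q\bigr)$, by inserting and expanding a factor $\frac12\bigl(1\pm\bigl(\frac{q'}q\bigr)\bigr)$. Now $\cL_v$ is constant for $v\in\Sigma'$, while $\cL_q$ depends only on $q$ and $\cL_{q'}$ only on $q'$. Write
\[
x=x'+x_q+x_{q'},\qquad x'\in H^1_{\Sigma'}(U),\quad x_q\in Z_q,\quad x_{q'}\in Z_{q'}.
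\]
Fix $x'$ and the $y_v$ for $v\in\Sigma'$. For each $q$, number the $O(1)$ possible pairs $(x_q,y_q)$ and fix the number, and do the same for $q'$. Thus $(x_q,y_q)$ becomes a function of $q$, and $(x_{q'},y_{q'})$ a function of $q'$.

Apart from the choice of the other primes, we have made at most $(\log X)^{c_3}$ choices, where $c_3$ depends only on $F$. In each resulting sum, the summand is the product of a bounded function of $q$, a bounded function of $q'$, and
\begin{equation}\label{eq:phase}
\Bigl(\frac{q'}q\Bigr)^{\nu}(-1)^{\langle x_q,y_{q'}\rangle_{q'}+\langle x_{q'},y_q\rangle_q},\qquad\nu\in\{0,1\}.
\end{equation}

We next express \eqref{eq:phase} as a Hecke character evaluated at a prime above $q'$. Let $y_q^*\in Z_q^*$ agree with $y_q$ modulo unramified classes. Since $x_{q'}$ is unramified at $q$, global reciprocity gives
\[
\langle x_{q'},y_q\rangle_q=\langle x_{q'},y_q^*\rangle_q=\langle x_{q'},y_q^*\rangle_{q'}+\sum_{v\in S}\langle x_{q'},y_q^*\rangle_v.
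\]
For each $q'$, fix a decomposition group, with Frobenius element $\Fr_{q'}$ of image $\gamma\in\Gamma$. It determines a prime $\mathfrak Q'$ of $L^\gamma$ of norm $q'$. Let $u\in U^\gamma$ and $\lambda\in(U^*)^\gamma$ be the values of $x_{q'}$ and $y_{q'}$ on a generator of tame inertia. As $x_q$ and $y_q^*$ are unramified at $q'$,
\[
\langle x_q,y_{q'}\rangle_{q'}=\lambda\bigl(x_q(\Fr_{q'})\bigr),\qquad\langle x_{q'},y_q^*\rangle_{q'}=y_q^*(\Fr_{q'})(u).
\]

Split the primes $q'$ into $O(1)$ classes according to $\gamma$, $u$, $\lambda$ and the restrictions of $x_{q'}$ to the places of $S$. On each class, \eqref{eq:phase} is a sign depending only on $q$ times $\phi_q(\mathfrak Q')$, where
\[
\phi_q(g)=\chi_{q^*}(g)^\nu(-1)^{\lambda(x_q(g))+y_q^*(g)(u)}\qquad(g\in G_{L^\gamma})
\]
and $q^*=(-1)^{(q-1)/2}q$. This is a character, because $u$ and $\lambda$ are fixed by $\gamma$. It is unramified outside $S\cup\{q\}$.

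We claim that $\phi_q$ is ramified above $q$. Let $I\subset G_L$ be the closed subgroup generated by all inertia groups above $q$. The homomorphism
\[
(x_q,y_q^*,\chi_{q^*}):I\longrightarrow U\oplus U^*\oplus\F_2
\]
is $G_\Q$-equivariant. By \eqref{eq:simple}, its image is the direct sum of those summands onto which it projects non-trivially. Since we are in case (4), either $x_q\neq0$ and $\lambda\neq0$, or $y_q^*\neq0$ and $u\neq0$. In both situations $\phi_q$ is non-trivial on $I$, as claimed.

The characters $\phi_q$ are therefore pairwise distinct, and Lemma \ref{lem:bilinear} applies. An interval of the partition with left endpoint $Y\leq X$ contains $\gg Y(\log X)^{-2}$ primes. So the mean of $\Theta_4$ over the box is
\[
\ll(\log X)^{c_3+4}\,y^{-\kappa}.
\]
This is $o(1)$ when $B_1>(c_3+4)/\kappa$, which proves the lemma.
\end{proof}

\end{document}
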